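\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dd}{\,{\rm d}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}
\title[Discrete restriction below the tenth moment]{Discrete restriction for $(x,x^3)$ below the tenth moment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{42B05, 11L07, 11D45, 35Q53}
\keywords{Discrete restriction, cubic Weyl sums, determinant method}

\begin{abstract}
Let $Ea(\alpha,\beta)=\sum_{|n|\le N}a(n)e(\alpha n^3+\beta n)$. We prove the conjectured estimate
\[
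\|Ea\|_{L^p(\T^2)}\lesssim_p N^{\frac12-\frac4p}\|a\|_{\ell^2(\Z)}
\]
for every $p>148/15$, and at $p=148/15$ with an extra factor $N^\epsilon$. The best previous range was $p>10$. We also lower the exponent of $N$ in the eighth moment from $1/2-1/47500$ to $7/15$. Two of the underlying estimates extend to all curves $(x,\phi(x))$ with $\phi$ an integer polynomial of degree at least three.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the moments of the extension operator
\[
Ea(\alpha,\beta):=\sum_{|n|\le N}a(n)e(\alpha n^3+\beta n)\qquad((\alpha,\beta)\in\T^2),
\]
where $a$ is a complex sequence, $e(t)=e^{2\pi it}$ and $\T=\R/\Z$. The problem originates in Bourgain's work \cite{Bo93} on the periodic KdV equation. Hughes and Wooley \cite{HW} formulate the expected answer as follows.

\begin{conjecture}\label{conj}
Whenever $1\le p\le\infty$, one has, uniformly in $N$ and $a$,
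\begin{equation}\label{sharp}
\|Ea\|_{L^p(\T^2)}\lesssim_p\bigl(1+N^{\frac12-\frac4p}\bigr)\|a\|_{\ell^2(\Z)}.
\end{equation}
\end{conjecture}

The constant sequence shows that the right hand side cannot be reduced. Much of the literature deals with the weaker assertion that, for all $\epsilon>0$,
\begin{equation}\label{loss}
\|Ea\|_{L^p(\T^2)}\lesssim_{p,\epsilon}N^\epsilon\bigl(1+N^{\frac12-\frac4p}\bigr)\|a\|_{\ell^2(\Z)}.
\end{equation}
Bourgain \cite{Bo93} obtained \eqref{loss} for $p\le6$. On the other side of the critical exponent $8$, it was proved for $p\ge14$ by Hu and Li \cite{HL}, for $p\ge12$ by Lai and Ding \cite{LD}, and for $p\ge10$ by Hughes and Wooley \cite{HW}, who also obtained \eqref{sharp} for $p>10$.

Two recent papers go further in other directions. Interpolating the sixth and tenth moments gives $\|Ea\|_8^8\lesssim N^{1/2+\epsilon}\|a\|_2^8$, and Lai and Wu \cite{LW} replace $1/2$ here by $1/2-1/47500$. Maldague \cite{Ma} extends Wooley's ninth moment estimate \cite{Wo15} for constant coefficients to the bound $\|Ea\|_9^9\lesssim N^{9/2+\epsilon}\|a\|_2\|a\|_\infty^8$. This has the strength of \eqref{loss} when $\|a\|_2$ is comparable to $N^{1/2}\|a\|_\infty$, but not for general sequences. Neither paper enlarges the range of $p$ in \eqref{sharp} or \eqref{loss}. We do so here.

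\begin{theorem}\label{main}
The estimate \eqref{loss} holds for $p=148/15$, and \eqref{sharp} holds for every $p>148/15$.
\end{theorem}

Since $148/15=10-2/15$, the tenth moment in particular now holds with no $\epsilon$-loss. We derive Theorem~\ref{main} from two estimates for the eighth moment. The first improves the theorem of Lai and Wu.

\begin{theorem}\label{eighth}
For each $\epsilon>0$, one has
\[
\int_{\T^2}|Ea|^8\lesssim_\epsilon N^{\frac7{15}+\epsilon}\|a\|_2^8.
\]
\end{theorem}

The second gives the conjectured bound on the set where $Ea$ is large.

\begin{theorem}\label{high}
There is an absolute constant $C$ such that, for each $\epsilon>0$,
\[
\int_{\{|Ea|\ge CN^{1/4}\|a\|_2\}}|Ea|^8\lesssim_\epsilon N^\epsilon\|a\|_2^8.
\]
\end{theorem}

Maldague \cite[Theorem 2]{Ma} proved this with the larger quantity $N^{1/4}\|a\|_4$ in place of $\|a\|_2$, both in the threshold and in the bound. Our proof uses her idea of comparing the energy of a slice with its diagonal part. We first sort the differences $n-m$ by their weight, which yields the $\ell^2$ norm and dispenses with her high-low decomposition.

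The main new ingredient lies in the proof of Theorem~\ref{eighth}. For a set $\cA$ of $A$ integers, Lai and Wu \cite[Section 3]{LW} interpret $\|E\1_\cA\|_8^8$ as the number of edges in a graph on $\Z^2$, and bound it by $N^\epsilon(A^{9/2}+NA^3)$. The second term gives no saving when $A$ is near $N^{1/2}$. In Section~\ref{s:sets} we remove this term altogether. As in \cite{LW}, we use the fact that the ends of an edge of width $h$ are congruent modulo $h$. We exploit it through a two-dimensional form of the divisor bound, proved in Section~\ref{s:div}. This rests on the determinant method of Bombieri and Pila \cite{BP}, Heath-Brown \cite{HB} and Salberger \cite{Sa}, and is related to the work of Helfgott and Venkatesh \cite{HV} and Walsh \cite{Wa} on ill-distributed sets. Very dense sets are treated in Section~\ref{s:dense} using the shifting argument of \cite{Wo15}. The two bounds meet at $A=N^{14/15}$, and this determines our exponents. The estimate \eqref{loss} remains open for $6<p<148/15$. Generalizations are recorded in Section~\ref{s:gen}.

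Throughout, $N\ge2$ and $a(n)=0$ for $|n|>N$. Implicit constants may depend on $p$ and on the arbitrarily small positive number $\epsilon$, whose value may change between occurrences. We write $|S|$ for the cardinality or measure of $S$, and $\|\theta\|$ for the distance from $\theta$ to $\Z$. Finally, we put
\[
K(\alpha,\beta):=\sum_{|n|\le N}e(\alpha n^3+\beta n).
\]

\section{The proof of Theorem~\ref{high}}\label{s:high}

As in \cite{HW}, the arithmetic enters through the factorisation
\begin{equation}\label{fact}
\bigl(n^3-(n-h)^3\bigr)-\bigl(m^3-(m-h)^3\bigr)=3h(n-m)(n+m-h).
\end{equation}
We use two consequences of it, for integers $h,n,m$ of size $O(N)$.
\begin{itemize}
\item[(D1)] Given $h\ne0$ and $n$, the left hand side of \eqref{fact} vanishes for at most two values of $m$.
\item[(D2)] Given $l\ne0$, it equals $l$ for $O(N^\epsilon)$ triples $(h,n,m)$.
\end{itemize}
Put
\begin{gather*}
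B_h(\alpha):=\sum_na(n)\overline{a(n-h)}\,e\bigl(\alpha(n^3-(n-h)^3)\bigr),\\
w_h:=\sum_n|a(n)a(n-h)|^2,
\end{gather*}
so that $|Ea(\alpha,\beta)|^2=\sum_{|h|\le2N}B_h(\alpha)e(h\beta)$ and $\sum_hw_h=\|a\|_2^4$.

\begin{lemma}\label{var}
Let $\cH$ be a set of non-zero integers, put $F=\sum_{h\in\cH}|B_h|^2$, and let $\overline F$ be the mean value of $F$. Then
\[
\overline F\le2\sum_{h\in\cH}w_h\quad\text{and}\quad\int_\T|F-\overline F|^2\dd\alpha\lesssim N^\epsilon\sum_{h\in\cH}w_h^2.
\]
\end{lemma}

\begin{proof}
Write $b_h(n)=a(n)\overline{a(n-h)}$. The $l$-th Fourier coefficient of $F$ is the sum of $b_h(n)\overline{b_h(m)}$ over the triples with $h\in\cH$ for which \eqref{fact} equals $l$. The first bound follows from (D1) and Cauchy's inequality. When $l\ne0$, it follows from (D2) that the squared modulus of this coefficient is $O(N^\epsilon)$ times the sum of $|b_h(n)b_h(m)|^2$ over the same triples. Summing over $l$ and applying Parseval's identity gives the second bound.
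\end{proof}

\begin{proof}[Proof of Theorem~\ref{high}]
Normalise so that $\|a\|_2=1$, and let $J$ be the least integer with $2^J\ge N$. Partition the integers $h$ with $0<|h|\le2N$ into the classes
\[
\cH_j=\{h:2^{-j-1}<w_h\le2^{-j}\}\quad(0\le j<J),\qquad\cH_J=\{h:w_h\le2^{-J}\}.
\]
For every $j$ we have $|\cH_j|\le2^{j+2}$ and $\sum_{h\in\cH_j}w_h^2\le2^{-j}$. Define
\[
G_j(\alpha,\beta)=\sum_{h\in\cH_j}B_h(\alpha)e(h\beta),\qquad F_j(\alpha)=\int_\T|G_j|^2\dd\beta=\sum_{h\in\cH_j}|B_h|^2.
\]

Suppose that $T^2\ge2^{j+4}$, and let $Y$ be the projection of $\{|G_j|\ge T\}$ onto the $\alpha$-axis. On $Y$, Cauchy's inequality gives $F_j\ge2^{-j-2}T^2\ge4$. Since $\overline F_j\le2$, we have $F_j\le2(F_j-\overline F_j)$ there. Lemma~\ref{var} therefore shows that
\begin{equation}\label{Gj}
T^2\,|\{|G_j|\ge T\}|\le\int_YF_j\le\frac{2^{j+4}}{T^2}\int_\T|F_j-\overline F_j|^2\lesssim\frac{N^\epsilon}{T^2}.
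\end{equation}

Now let $\lambda\ge CN^{1/4}$. At a point where $|Ea|\ge\lambda$, we have $\sum_j|G_j|\ge\lambda^2-1\ge\lambda^2/2$. Hence there is a $j$ for which
\[
|G_j|\ge T_j:=\frac{\lambda^2}{4(J+1-j)^2}.
\]
As $N>2^{J-1}$, a sufficiently large absolute $C$ ensures that $T_j^2\ge2^{j+4}$ for all $j$. Thus \eqref{Gj} gives $|\{|Ea|\ge\lambda\}|\lesssim N^\epsilon\lambda^{-8}$. Since $|Ea|^2\le2N+1$, we conclude by summing over $O(\log N)$ dyadic values of $\lambda$.
\end{proof}

\section{A divisor estimate for sets of lattice points}\label{s:div}

Let $P\subset\Z^2$ be finite. Denote by $V_j(P)\subset\Q^P$ the space of restrictions to $P$ of rational polynomials of degree at most $j$, and by $\rho_j=\rho_j(P)$ its dimension. We define
\[
\delta(P):=\sum_{j\ge0}(|P|-\rho_j)=\sum_{j\ge1}j(\rho_j-\rho_{j-1}).
\]
This quantity is unchanged by translating or dilating $P$. Since $\rho_j\le\binom{j+2}2$, one has
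\begin{equation}\label{lower}
\delta(P)\gtrsim|P|^{3/2}\qquad(|P|\ge2),
\end{equation}
while $\delta(P)=0$ when $|P|\le1$.

For $q\ge1$, let $\delta_q(P)$ be the sum of $\delta(S)$, as $S$ runs over the intersections of $P$ with the residue classes of $\Z^2$ modulo $q$. Each $\rho_j$ is subadditive under disjoint unions, so $\delta$ is superadditive. In particular,
\begin{equation}\label{mono}
\delta_{qr}(P)\le\delta_q(P)\qquad(q,r\ge1).
\end{equation}
When $P$ consists of two points, the next lemma is the usual divisor bound.

\begin{lemma}\label{divisor}
If $B\ge1$ and $P\subset\Z^2\cap[-B,B]^2$, then
\[
\sum_{q\ge1}\delta_q(P)\lesssim B^\epsilon\delta(P).
\]
\end{lemma}

\begin{proof}
We may suppose that $|P|\ge2$. Let $\cL(P)\subset\Z^P$ be the lattice of restrictions to $P$ of polynomials with integer coefficients, and let $\iota(P)$ be its index in $\Z^P$. There is a basis of $\Q^P$ consisting of monomials, of which $\rho_j-\rho_{j-1}$ have degree $j$. Their degrees sum to $\delta(P)$, so the determinant of their values on $P$ is non-zero and at most $|P|!\,B^{\delta(P)}$ in modulus. It is a multiple of $\iota(P)$. By \eqref{lower}, therefore,
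\begin{equation}\label{arch}
\log\iota(P)\le(\log B+O(1))\,\delta(P).
\end{equation}

Let $\varpi$ be a prime, and consider a set of the form $S=c+\varpi S'$ with $c\in\Z^2$ and $S'\subset\Z^2$. Identify functions on $S$ with functions on $S'$. The groups $\cL_j=\cL(S')\cap V_j(S')$ form an increasing chain of primitive sublattices of $\cL(S')$. Hence $\cL(S')$ has a basis whose first $\rho_j(S')$ members span $\cL_j$, for every $j$. It follows that $\sum_j\varpi^j\cL_j$ has index $\varpi^{\delta(S)}$ in $\cL(S')$. Any integer polynomial $f$ has an expansion $f(c+\varpi z)=\sum_j\varpi^jf_j(z)$, with $f_j$ an integer form of degree $j$. Thus $\cL(S)\subset\sum_j\varpi^j\cL_j$, and so
\[
\varpi^{\delta(S)}\iota(S')\mid\iota(S).
\]
Moreover, as $S$ runs over the classes of $P$ modulo $\varpi$, we have $\cL(P)\subset\bigoplus_S\cL(S)$, whence $\prod_S\iota(S)$ divides $\iota(P)$. Applying these two facts in turn to the sets $S'$, and continuing, we find that the exponent of $\varpi$ in $\iota(P)$ is at least $\sum_{k\ge1}\delta_{\varpi^k}(P)$. With $\Lambda$ the von Mangoldt function, this means that
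\begin{equation}\label{finite}
\sum_{r}\Lambda(r)\delta_r(P)\le\log\iota(P).
\end{equation}

Each class of $P$ modulo $q$ is a translate of $qS'$ for some $S'\subset\Z^2\cap[-2B,2B]^2$. Apply \eqref{arch} and \eqref{finite} to each such $S'$ and sum. We obtain
\begin{equation}\label{step}
\sum_r\Lambda(r)\delta_{qr}(P)\le L\,\delta_q(P)\qquad(q\ge1),
\end{equation}
where $L=\log B+O(1)$.

Now put $\mathcal D(s)=\sum_q\delta_q(P)q^{-s}$. This is a finite sum, and it tends to $\delta(P)>0$ as $s\to\infty$. Fix $y>1$. Using \eqref{mono} for $r\le y$ and \eqref{step} for $r>y$, we see that when $s\ge0$,
\[
-\mathcal D'(s)=\sum_{q,r}\frac{\Lambda(r)\delta_{qr}(P)}{(qr)^s}\le\Bigl(2^{-s}\sum_{r\le y}\Lambda(r)+Ly^{-s}\Bigr)\mathcal D(s).
\]
Dividing by $\mathcal D(s)$ and integrating over $[0,\infty)$ gives
\[
\log\frac{\mathcal D(0)}{\delta(P)}\le O_y(1)+\frac L{\log y}.
\]
The lemma follows on taking $y=\exp(1/\epsilon)$.
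\end{proof}

We also need to know that \eqref{lower} is nearly an equality when $P$ does not concentrate on curves.

\begin{lemma}\label{generic}
Let $\lambda\ge1$, and let $P\subset\Z^2$ be finite and non-empty. Suppose that every rational polynomial of degree $d\ge1$ vanishes at no more than $\lambda d$ points of $P$. Then $\delta(P)\lesssim\lambda|P|\log(2|P|)$.
\end{lemma}

\begin{proof}
Call a set $S$ \emph{$d$-free} if $\rho_d(S)=|S|$. Equivalently, for each $v\in S$ there is a polynomial $f_v$ of degree at most $d$ which equals $1$ at $v$ and $0$ elsewhere on $S$. In this case the polynomials
\[
(X-v_1)f_v,\qquad(Y-v_2)f_v\qquad(v\in S),\qquad\text{and}\qquad1-\sum_{v\in S}f_v
\]
have degree at most $d+1$, and their common zero set is exactly $S$. On taking products, we see that a disjoint union of $d_i$-free sets is $\sum_i(d_i+1)$-free.

We partition $P$ greedily. Suppose that $m\ge1$ points remain, and let $d\ge0$ be the largest integer with $\lambda d<m$. No non-zero polynomial of degree at most $d$ vanishes at all these points. They therefore contain a $d$-free subset of size $\binom{d+2}2$, which we remove. Its cost $d+1$ amounts to $2/(d+2)\le2\lambda/m$ for each point removed. The total cost is thus at most $2\lambda\sum_{m\le|P|}1/m$. Hence $\rho_j(P)=|P|$ for all $j\ge2\lambda(1+\log|P|)$, and the conclusion follows.
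\end{proof}

\section{The eighth moment for characteristic functions}\label{s:sets}

In this section and the next, $\cA$ is a subset of $\Z\cap[-N,N]$ with $A$ elements. Our aim here is the following estimate.

\begin{theorem}\label{sets}
One has
\[
\int_{\T^2}|E\1_\cA|^8\lesssim N^\epsilon A^{9/2}.
\]
\end{theorem}

Following \cite{LW}, we call $u,v\in\Z^2$ \emph{adjacent} when
\begin{equation}\label{chord}
u-v=(x-y,\,x^3-y^3)
\end{equation}
for some distinct $x,y\in\cA$. The \emph{width} of such a pair is $h=|u_1-v_1|\ge1$, and we have $u\equiv v\pmod h$. Write $I(P,Q)$ for the number of adjacent pairs in $P\times Q$.

Suppose that $P$ lies in a vertical line. By (D2), two distinct points of $P$ have $O(N^\epsilon)$ common neighbours. If $d(v)$ is the number of neighbours of $v$ in $P$, then $\sum_vd(v)(d(v)-1)\lesssim N^\epsilon|P|^2$. Since $d\le1+\sqrt{d(d-1)}$, Cauchy's inequality gives
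\begin{equation}\label{column}
I(P,Q)\lesssim|Q|+N^\epsilon|P||Q|^{1/2}.
\end{equation}
This observation is from \cite[Section 3]{LW}. Our task is to pass from vertical lines to arbitrary sets.

By a \emph{curve} of degree $d$ we mean the zero set of an irreducible polynomial of degree $d$ in $\Q[X,Y]$. We use the theorem of Binyamini, Cluckers and Novikov \cite{BCN}: there are absolute constants $c$ and $\kappa$ such that, when $B>2$, a curve of degree $d$ contains at most
\begin{equation}\label{BCN}
c\,d^2B^{2/d}(\log B)^\kappa
\end{equation}
points of $\Z^2\cap[-B,B]^2$. Their result counts rational points of height at most $B$ on the projective closure. For a curve that is not absolutely irreducible, the bound $d^2$ follows from B\'ezout's theorem.

\begin{lemma}\label{graph}
Let $B=3N^3$ and $P\subset\Z^2\cap[-B,B]^2$. Then
\[
I(P,P)\lesssim N^\epsilon|P|^{3/2}+A|P|.
\]
\end{lemma}

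\begin{proof}
We first show that every $Q\subset P$ satisfies
\begin{equation}\label{Idelta}
I(Q,Q)\lesssim N^\epsilon\delta(Q).
\end{equation}
A pair of width $h$ lies in a single class $S$ of $Q$ modulo $h$, and then $|S|\ge2$. Let $S_k$ be the set of points of $S$ with first coordinate $k$. By \eqref{column} and \eqref{lower}, the number of pairs of width $h$ in $S$ is
\[
2\sum_kI(S_{k+h},S_k)\lesssim N^\epsilon|S|^{3/2}\lesssim N^\epsilon\delta(S).
\]
Summing over $S$ and $h$ gives $I(Q,Q)\lesssim N^\epsilon\sum_h\delta_h(Q)$, so \eqref{Idelta} follows from Lemma~\ref{divisor}.

Put $m=|P|$ and $D=\lceil1/\epsilon\rceil$. We may suppose that $m>D^4$. As long as some curve $Z_i$ of degree at most $D$ contains more than $m^{1/2}$ of the remaining points of $P$, we remove those points and call the set removed $P_i$. This produces distinct curves $Z_1,\dots,Z_t$, with $t\le m^{1/2}$, and a remainder $P_0$. We have
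\[
I(P,P)\le I(P_0,P_0)+2\sum_{i=1}^tI(P_i,P).
\]

Any curve of degree $d$ contains $O(N^{7\epsilon}m^{1/2}d)$ points of $P_0$. This holds by construction when $d\le D$, by \eqref{BCN} when $D<d\le m^{1/2}$, and trivially when $d>m^{1/2}$. By factorising, we obtain the same bound for the zeros of any polynomial of degree $d$. Lemma~\ref{generic} and \eqref{Idelta} therefore give $I(P_0,P_0)\lesssim N^\epsilon m^{3/2}$.

If $Z_i$ is a vertical line, then \eqref{column} gives $I(P_i,P)\lesssim m+N^\epsilon|P_i|m^{1/2}$. These indices contribute $O(N^\epsilon m^{3/2})$ in total.

Suppose instead that $Z_i$ is not a vertical line. Let $f_i$ be an irreducible defining polynomial with coprime integer coefficients. Since $|P_i|>D^2$, B\'ezout's theorem shows that every polynomial of degree at most $\deg f_i$ vanishing on $P_i$ is a scalar multiple of $f_i$. By Cramer's rule, the coefficients of $f_i$ are bounded by $N^{O_D(1)}$. We distinguish two kinds of point $v\in P$.

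When $v\notin Z_i$, a neighbour $u\in P_i$ at width $h$ satisfies $f_i(v)\equiv f_i(u)=0\pmod h$. Thus $h$ divides the non-zero integer $f_i(v)$, and there are $O(N^\epsilon)$ choices for $h$. Each choice confines $u$ to two vertical lines, which together meet $Z_i$ in at most $2D$ points. Summing over $v$ and $i$, the contribution is $O(N^\epsilon mt)=O(N^\epsilon m^{3/2})$.

When $v\in Z_i$, its neighbours in $P_i$ arise from zeros in $\cA^2$ of the polynomial
\[
f_i(v_1+x-y,\ v_2+x^3-y^3).
\]
This has degree at most $3D$. It is not identically zero, because the Jacobian of $(x-y,x^3-y^3)$ is not identically zero. It therefore has at most $3DA$ zeros in $\cA^2$ (see \cite[Lemma 3.5]{HW}). A point of $P\cap Z_i$ lies either in $P_i$ or on an earlier curve, so B\'ezout's theorem gives
\[
\sum_i|P\cap Z_i|\le m+D^2t^2\lesssim m.
\]
These points contribute $O(Am)$, and the proof is complete.
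\end{proof}

\begin{proof}[Proof of Theorem~\ref{sets}]
Let $r(u)$ be the number of triples in $\cA^3$ with sum $u_1$ and sum of cubes $u_2$. Bourgain's estimate, which is the case $p=6$ of \eqref{loss}, gives $\sum_ur(u)^2\lesssim N^\epsilon A^3$. For each of the $O(\log N)$ powers of two $\rho\le A^3$, put
\[
P_\rho=\{u:\rho\le r(u)<2\rho\},\qquad g_\rho(\alpha,\beta)=\sum_{u\in P_\rho}e(\alpha u_2+\beta u_1).
\]
Then $|P_\rho|\lesssim N^\epsilon A^3\rho^{-2}$. The Fourier coefficients of $(E\1_\cA)^4$ are non-negative, and are bounded by those of $2\sum_\rho\rho\,g_\rho E\1_\cA$. Hence
\[
\|E\1_\cA\|_8^4\le2\sum_\rho\rho\,\|g_\rho E\1_\cA\|_2.
\]
By orthogonality, $\|g_\rho E\1_\cA\|_2^2$ counts the solutions of \eqref{chord} with $u,v\in P_\rho$ and $x,y\in\cA$. Those with $x=y$ number $A|P_\rho|$. By (D1), the others number at most $2I(P_\rho,P_\rho)$. Lemma~\ref{graph} now gives
\[
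\rho^2\|g_\rho E\1_\cA\|_2^2\lesssim N^\epsilon\rho^2\bigl(|P_\rho|^{3/2}+A|P_\rho|\bigr)\lesssim N^\epsilon A^{9/2},
\]
and the theorem follows.
\end{proof}

\section{The proof of Theorem~\ref{eighth}}\label{s:dense}

Theorem~\ref{sets} saves a power of $N$ unless $A$ is close to $N$. In that case we compare with the complete sum $K$. Lai and Wu make this comparison in all eight variables, and we gain by making it in only four. With $C$ as in Theorem~\ref{high}, let
\[
\mathfrak H=\{|K|\ge CN^{1/4}(2N+1)^{1/2}\},\qquad\mathfrak h=\T^2\setminus\mathfrak H.
\]
The next lemma is essentially due to Wooley \cite{Wo15}, and we give a proof in the form that we need.

\begin{lemma}\label{twelve}
One has $\int_{\mathfrak H}|K|^8\lesssim N^{4+\epsilon}$ and $\int_{\mathfrak h}|K|^{12}\lesssim N^{7+\epsilon}$.
\end{lemma}

\begin{proof}
The first estimate is a case of Theorem~\ref{high}. For the second, let $\mathfrak M$ be the set of $\alpha\in\T$ with $\|q\alpha\|\le N^{-2}$ for some $1\le q\le N$, so that $|\mathfrak M|\le2/N$. By Lemma~\ref{var}, the function $\int_\T|K|^4\dd\beta$ has mean $O(N^2)$ and variance $O(N^{3+\epsilon})$. Therefore
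\[
\int_{\mathfrak M\times\T}|K|^4\lesssim N^2|\mathfrak M|+N^{3/2+\epsilon}|\mathfrak M|^{1/2}\lesssim N^{1+\epsilon}.
\]
Since $|K|^8\lesssim N^6$ on $\mathfrak h$, the points with $\alpha\in\mathfrak M$ make an acceptable contribution.

To treat the other points, put
\[
\Phi(\alpha,\theta)=\int_\T\Bigl|\sum_{|z|\le2N}e(\alpha z^3+\theta z^2+\beta z)\Bigr|^{12}\dd\beta=\sum_{|k|\le24N^2}\Phi_k(\alpha)e(k\theta).
\]
As $\Phi\ge0$, we have $|\Phi_k|\le\Phi_0$. Let $y$ be an integer with $1\le y\le N$. In the sum $K$, substitute $n=z+y$, and detect the condition $|n|\le N$ with the Dirichlet kernel, whose $L^1$ norm is $O(\log N)$. Minkowski's inequality and a translation in $\beta$ give
\[
\int_\T|K(\alpha,\beta)|^{12}\dd\beta\lesssim N^\epsilon\Phi(\alpha,3\alpha y).
\]
On averaging over $y$, the right hand side becomes
\[
\lesssim N^{\epsilon-1}\Phi_0(\alpha)\sum_{|k|\le24N^2}\min\{N,\|3k\alpha\|^{-1}\}.
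\]
When $\alpha\notin\mathfrak M$, Dirichlet's theorem supplies a reduced fraction $r/q$ with $N<q\le N^2$ and $|\alpha-r/q|\le q^{-2}$. The last sum is then $O(N^2\log N)$, by \cite[Lemma 2.2]{Va}. Finally, $\int_\T\Phi_0$ counts the solutions of
\[
\sum_{i=1}^6(x_i^j-y_i^j)=0\quad(1\le j\le3),\qquad|x_i|,|y_i|\le2N.
\]
This number is $O(N^{6+\epsilon})$, by the cubic case of Vinogradov's mean value theorem \cite{Wo16,BDG}. The second estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{eighth}]
Write $f=E\1_\cA$ and $M=\int_{\T^2}|f|^8$. The integral $M$ counts solutions of a pair of equations in eight variables from $\cA$. Allowing four of them to range over all of $\Z\cap[-N,N]$ gives $M\le\int_{\T^2}|f|^4|K|^4$. By H\"older's inequality, Lemma~\ref{twelve} and the sixth moment estimate,
\begin{align*}
M&\le M^{1/2}\Bigl(\int_{\mathfrak H}|K|^8\Bigr)^{1/2}+\Bigl(\int_{\T^2}|f|^6\Bigr)^{2/3}\Bigl(\int_{\mathfrak h}|K|^{12}\Bigr)^{1/3}\\
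&\lesssim N^\epsilon\bigl(M^{1/2}N^2+A^2N^{7/3}\bigr).
\end{align*}
Thus $M\lesssim N^\epsilon(N^4+A^2N^{7/3})$. We use this bound when $A>N^{14/15}$, and Theorem~\ref{sets} otherwise. In both cases,
\[
\|E\1_\cA\|_8^8\lesssim N^{7/15+\epsilon}A^4.
\]

For a general sequence with $\|a\|_2=1$, put $\cA_j=\{n:2^{-j-1}<|a(n)|\le2^{-j}\}$ for $j\ge0$. Then $|\cA_j|\le\min\{4^{j+1},2N+1\}$. Replacing $a$ by the majorant $\sum_j2^{-j}\1_{\cA_j}$ does not decrease an even moment. Hence
\begin{equation}\label{layer}
\|Ea\|_8\le\sum_{j\ge0}2^{-j}\|E\1_{\cA_j}\|_8\lesssim N^{7/120+\epsilon}\sum_{j\ge0}2^{-j}|\cA_j|^{1/2}.
\end{equation}
The last sum is $O(\log N)$, which proves the theorem.
\end{proof}

\section{The proof of Theorem~\ref{main}}\label{s:main}

Let $\|a\|_2=1$ and $8\le p<\infty$. Apply Theorem~\ref{eighth} where $|Ea|<CN^{1/4}$, and Theorem~\ref{high} together with $|Ea|^2\le2N+1$ elsewhere. This gives
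\begin{equation}\label{split}
\int_{\T^2}|Ea|^p\lesssim N^\epsilon\bigl(N^{\frac{p-8}4+\frac7{15}}+N^{\frac{p-8}2}\bigr).
\end{equation}
The two terms agree at $p_0=148/15$, so \eqref{loss} holds for $p=p_0$.

To remove $N^\epsilon$ when $p>p_0$, we need a loss-free bound for the very largest values. This is a standard application of Bourgain's method \cite{Bo89}, and we supply the details.

\begin{lemma}\label{top}
If $\|a\|_2=1$ and $1\le R\le N^{1/20}$, then the set $S=\{|Ea|^2\ge N/R\}$ has measure $O(R^{9/2}N^{-4})$.
\end{lemma}

\begin{proof}
We may suppose that $N$ is large. For $Q\ge1$, let $\mathfrak M(Q)$ be the set of $\alpha$ with $\|q\alpha\|\le QN^{-3}$ for some $1\le q\le Q$. We begin by recalling why
\begin{equation}\label{weyl}
|K(\alpha,\beta)|\lesssim N^{9/10}+NQ^{-1/3+\epsilon}\qquad(\alpha\notin\mathfrak M(Q)).
\end{equation}
Choose a reduced fraction $r/q$ with $q\le N^{5/2}$ and $|q\alpha-r|\le N^{-5/2}$. If $q>N^{1/2}$, then Weyl's inequality \cite[Lemma 2.4]{Va} gives $|K|\lesssim N^{7/8+\epsilon}$. Otherwise, write $\alpha=r/q+\xi$ and $\beta=b/q+\zeta$, with $b\in\Z$ and $|\zeta|\le1/(2q)$. Along a residue class modulo $q$, the phase $\xi n^3+\zeta n$ has derivative at most $3/4$ in modulus, and this derivative is monotone on each side of $0$. Replacing the sum over each class by an integral \cite[Lemma 4.8]{Ti}, we obtain
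\[
K=\frac1q\sum_{n=1}^qe\Bigl(\frac{rn^3+bn}q\Bigr)\int_{-N}^Ne(\xi x^3+\zeta x)\dd x+O(q).
\]
The complete sum is $O(q^{2/3+\epsilon})$ and the integral is $O(N(1+N^3|\xi|)^{-1/3})$, by \cite[Theorems 7.1 and 7.3]{Va}. Since $q(1+N^3|\xi|)>Q$, this confirms \eqref{weyl}.

Let $\alpha_1,\dots,\alpha_T$ be a maximal $N^{-3}$-separated subset of the projection of $S$ onto the $\alpha$-axis. By Parseval's identity, each fibre of $S$ has measure at most $R/N$, so $|S|\le2TRN^{-4}$. It suffices to show that $T\lesssim R^{7/2}$.

Choose $\beta_j$ with $(\alpha_j,\beta_j)\in S$. Duality and Cauchy's inequality give
\[
T^2N/R\le\sum_{j,k}|K(\alpha_j-\alpha_k,\beta_j-\beta_k)|.
\]
The terms smaller than $N/(2R)$ contribute at most half the left hand side. Let $\mathcal N(Q)$ count the pairs with $\alpha_j-\alpha_k\in\mathfrak M(Q)$. Sorting the remaining terms by means of \eqref{weyl}, we find that
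\begin{equation}\label{pairs}
T^2/R\lesssim\sum_{Q\lesssim R^{3+\epsilon}}Q^{-1/3+\epsilon}\mathcal N(Q),
\end{equation}
where $Q$ runs over powers of two.

Put $W(l)=\sum_je(l\alpha_j)$, and let $\tau(l;Q)$ count the positive divisors of $l$ not exceeding $Q$. Majorising each condition $\|q\alpha\|\le QN^{-3}$ by a Fej\'er kernel gives
\[
\mathcal N(Q)\lesssim QN^{-3}\sum_{|l|\le N^3}\tau(l;Q)|W(l)|^2.
\]
In the range of \eqref{pairs} we have $Q^{10}\le N^3$, so
\[
\sum_{|l|\le N^3}\tau(l;Q)^{10}\le\sum_{q_1,\dots,q_{10}\le Q}\Bigl(1+\frac{2N^3}{\operatorname{lcm}(q_1,\dots,q_{10})}\Bigr)\lesssim N^3Q^\epsilon.
\]
The large sieve inequality gives $\sum_{|l|\le N^3}|W(l)|^2\lesssim N^3T$, and trivially $|W(l)|\le T$. By H\"older's inequality, therefore, $\mathcal N(Q)\lesssim Q^{1+\epsilon}T^{11/10}$. Substituting into \eqref{pairs} yields $T^{9/10}\lesssim R^{3+\epsilon}$, which suffices.
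\end{proof}

Now let $p_0<p<\infty$, the case $p=\infty$ being trivial. As $p>9$, summing Lemma~\ref{top} over dyadic ranges of $R$ shows that
\[
\int_{\{|Ea|^2\ge N^{19/20}\}}|Ea|^p\lesssim N^{p/2-4}.
\]
By \eqref{split} with exponent $p_0$, the rest of $\T^2$ contributes
\[
\lesssim N^{\frac{19}{40}(p-p_0)}N^{\frac{p_0}2-4+\epsilon}=N^{\frac p2-4-\frac{p-p_0}{40}+\epsilon}.
\]
Taking $\epsilon<(p-p_0)/40$ establishes \eqref{sharp}, and completes the proof of Theorem~\ref{main}.

\section{Generalizations}\label{s:gen}

The range of exponents improves when the support of $a$ is thin.

\begin{theorem}\label{thin}
Let $0\le\sigma\le1$. Then \eqref{loss} holds for $p\ge8+2\sigma$, for all sequences having at most $N^\sigma$ non-zero terms. In particular, it holds at $p=9$ for sequences with at most $N^{1/2}$ non-zero terms.
\end{theorem}

\begin{proof}
Using Theorem~\ref{sets} in the decomposition \eqref{layer} gives $\|Ea\|_8^8\lesssim N^{\sigma/2+\epsilon}\|a\|_2^8$. Hence \eqref{split} holds with $\sigma/2$ in place of $7/15$. Its second term dominates once $p\ge8+2\sigma$.
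\end{proof}

Sections~\ref{s:high} and \ref{s:sets} make little use of the particular polynomial $n^3$.

\begin{theorem}
Let $\phi\in\Z[x]$ have degree $k\ge3$. Then Theorems~\ref{high} and \ref{sets} remain valid when $n^3$ is replaced by $\phi(n)$ in the definition of $E$, with constants depending also on $\phi$.
\end{theorem}

\begin{proof}
In place of the left hand side of \eqref{fact}, we have
\[
\phi(n)-\phi(n-h)-\phi(m)+\phi(m-h).
\]
For $h\ne0$ this has degree $k-1$ in $m$, so (D1) holds with $k-1$ in place of two. It is divisible by both $h$ and $n-m$, and when these are fixed and non-zero it has degree $k-2\ge1$ in $n$. Thus (D2) also holds. The argument of Section~\ref{s:high} then applies, provided that we require $T^2\ge2^{j+3}(k-1)$ and enlarge $C$ accordingly.

In Section~\ref{s:sets}, we take $B$ to be a suitable multiple of $N^k$. Adjacent points are still congruent modulo their width, since $x-y$ divides $\phi(x)-\phi(y)$. The Jacobian $\phi'(x)-\phi'(y)$ is not identically zero, and the bound $3DA$ becomes $kDA$. The only other input is the estimate $\|Ea\|_6\lesssim N^\epsilon\|a\|_2$, which holds for the curve $(x,\phi(x))$ by \cite[Theorem 3.1]{HW}.
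\end{proof}

\end{document}
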